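# Intertwining relations and the sharp Young inequality for bosonic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that thermal states give the best constant in Young's inequality for the beam splitter, for all Schatten exponents and any number of modes. This was conjectured by De Palma, Trevisan, Giovannetti and Ambrosio. The result also holds for the two-mode amplifier and for any number of inputs. The proof combines an intertwining relation for weighted gradients with a comparison of quadratic forms at a maximizer. As applications, we obtain the entropy photon-number inequality for amplifiers, with no energy assumption, and the best constants in Werner's convolution inequality for operators.

## 1. Introduction

Gaussian functions give the best constant in Young's convolution inequality [1, 3], and the entropy power inequality follows as a limit [15]. For operators the question is harder, because entanglement obstructs the usual reduction to dimension one. We settle the operator version. One ingredient is an intertwining relation analogous to those that Chafaï and Joulin [5] developed for birth–death processes.

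Fix $n\ge1$. On the Fock space $\ell^2(\mathbb N^n)$, let $a=(a_1,\dots,a_n)$ be the annihilation operators, $N$ the total number operator, and $D(\xi)=\exp(\xi\cdot a^\dagger-\bar\xi\cdot a)$, $\xi\in\mathbb C^n$, the Weyl operators. The thermal state with $E\ge0$ photons per mode and its Schatten norms are
$$
\omega_E=\frac1{(E+1)^n}\Big(\frac E{E+1}\Big)^N,\qquad \|\omega_E\|_p=\mathsf n_p(E)^n,\qquad \mathsf n_p(E):=\big((E+1)^p-E^p\big)^{-1/p},
$$
with $\mathsf n_\infty(E)=1/(E+1)$. We write $p'$ for the exponent conjugate to $p$.

Given weights $s_i>0$ and signs $\sigma_i=\pm1$, put $A_i=a$ if $\sigma_i=1$ and $A_i=a^\dagger$ if $\sigma_i=-1$. For $X$ of trace class, set
$$
\chi_i^X(\xi):=\operatorname{Tr}\big[X\exp\big(\sqrt{s_i}\,(\xi\cdot A_i^\dagger-\bar\xi\cdot A_i)\big)\big].
$$
Suppose that $\sum_{i=1}^k\sigma_is_i=1$, and let $A_i$ act on the $i$th of $k$ tensor factors. Then $\sum_i\sqrt{s_i}A_i$ is again a family of $n$ annihilation operators. The reduction $\mathcal B(X_1,\dots,X_k)$ of $X_1\otimes\dots\otimes X_k$ to these modes is characterized by
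$$
\operatorname{Tr}[\mathcal B(X_1,\dots,X_k)D(\xi)]=\prod_{i=1}^k\chi_i^{X_i}(\xi).
$$
Thermal inputs give a thermal output:
$$
\mathcal B(\omega_{E_1},\dots,\omega_{E_k})=\omega_E,\qquad E+\tfrac12=\sum_{i=1}^ks_i\big(E_i+\tfrac12\big).\tag{1.1}
$$
The two basic examples have $k=2$:

- the *beam splitter*, with $s=(\lambda,1-\lambda)$, $\sigma=(1,1)$ and $0<\lambda<1$;
- the *amplifier*, with $s=(\gamma,\gamma-1)$, $\sigma=(1,-1)$ and $\gamma>1$.

De Palma, Trevisan, Giovannetti and Ambrosio [8] conjectured that, for the beam splitter,
$$
\sup_{X,Y\neq0}\frac{\|\mathcal B(X,Y)\|_r}{\|X\|_p\|Y\|_q}=\sup_{E_1,E_2\ge0}\frac{\|\mathcal B(\omega_{E_1},\omega_{E_2})\|_r}{\|\omega_{E_1}\|_p\|\omega_{E_2}\|_q}.\tag{1.2}
$$
This statement is at the top of their diagram of implications between Gaussian optimizer conjectures. Its entropic consequence is the entropy photon-number inequality of Guha, Erkmen and Shapiro [12]. After the weaker entropy power inequalities of [6, 13], that consequence was recently proved by OpenAI [17] for two inputs of finite energy. For a fixed Gaussian channel, where only one input varies, sharp norm inequalities were obtained in [7, 9, 11]; see also the recent preprints [2, 10] on Gaussian optimizers. We are not aware of an earlier proof of (1.2), even for $n=1$.

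Our starting point is an identity for the beam splitter. Take $n=1$, and consider the gradient $\nabla_EX:=(E+1)aX-EXa$, which vanishes at $\omega_E$. With $E$ as in (1.1),
$$
\nabla_E\,\mathcal B(X,Y)=\sqrt\lambda\,\mathcal B(\nabla_{E_1}X,Y)+\sqrt{1-\lambda}\,\mathcal B(X,\nabla_{E_2}Y).\tag{1.3}
$$
If $X=\phi(N)\omega_E$, the entries of $\nabla_EX$ are a weight times $\phi(m+1)-\phi(m)$. If moreover $Y=\omega_E$ and $\lambda=e^{-t}$, the beam splitter acts as the birth–death semigroup with birth rates $E(m+1)$ and death rates $(E+1)m$. Then (1.3) is an instance of the intertwining relation of [5]. In that paper, functional inequalities are obtained by combining the intertwining with a convexity estimate for $B^\varphi(\phi,\partial\phi)=\partial\phi\;\partial\varphi'(\phi)$. Our proof involves an operator version of this quantity, for $\varphi(t)=t^p$.

Two ideas are borrowed from the quantum literature. Intertwining was applied to quantum Ornstein–Uhlenbeck semigroups by Carlen and Maas [4]. The scheme of studying a regularized extremizer, and of strengthening its second-order condition by interpolating quadratic forms, originates to our knowledge in [17]. We claim no novelty for that scheme or for the entropic limit of our interpolation lemmas. The new difficulties are that each input has its own exponent and that the inputs interact in the second variation. Theorem 2.4 deals with both.

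Section 2 contains the intertwining relation, the comparison theorem and a symmetric form of Young's inequality. In Section 3 we deduce (1.2) (Section 3.1), the entropy photon-number inequalities (Section 3.2) and the sharp convolution inequality for operators (Section 3.3).

## 2. Intertwining relation and comparison of forms

We treat the output as one more input. In this section $i$ runs over $\{0,\dots,k\}$, where $k\ge1$, and we assume that
$$
\sum_{i=0}^k\sigma_is_i=0.\tag{2.1}
$$
For $\nu\ge0$ and trace class operators $X=(X_0,\dots,X_k)$, define
$$
I_\nu(X):=\pi^{-n}\int_{\mathbb C^n}e^{-\nu|\xi|^2}\prod_i\chi_i^{X_i}(\xi)\,d\xi .
$$
Each $\chi_i^{X_i}$ is bounded and square integrable, so the integral converges and $I_\nu(X)\to I_0(X)$ as $\nu\to0$. For thermal states,
$$
I_\nu(\omega_{E_0},\dots,\omega_{E_k})=\Big(\nu+\sum_is_i(E_i+\tfrac12)\Big)^{-n}.\tag{2.2}
$$
By (2.1), the phases in the Weyl relations cancel. Hence $\xi\mapsto\bigotimes_i\exp(\sqrt{s_i}(\xi\cdot A_i^\dagger-\bar\xi\cdot A_i))$ is a unitary representation of the group $\mathbb C^n$. Since the Fourier transform of a Gaussian is strictly positive, the spectral theorem gives, for $\nu>0$,
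$$
I_\nu(X)=\operatorname{Tr}[\Omega_\nu\,(X_0\otimes\dots\otimes X_k)],\qquad\Omega_\nu\text{ bounded, positive and injective.}\tag{2.3}
$$

For $\nu,\kappa>0$ we use the regularized form
$$
T(X):=I_\nu(JX_0J,\dots,JX_kJ),\qquad J:=e^{-\kappa N}.
$$
Call an operator *smooth* if it equals $e^{-tN}Be^{-tN}$ for some $t>0$ and some bounded $B$. Smooth operators are of trace class. They form a vector space, stable under adjoints and under multiplication on either side by $a_l$ and $a_l^\dagger$. Fix a mode $l\in\{1,\dots,n\}$ and define the weighted gradients
$$
\partial_{i,h}X:=e^hA_{i,l}X-e^{-h}XA_{i,l},\qquad h\in\mathbb R .
$$

**Lemma 2.1 (Intertwining).** *Let $h_0,\dots,h_k$ be real numbers with $h_i+\sigma_i\kappa\ne0$ and*
$$
2\nu+\sum_i\sigma_is_i\coth(h_i+\sigma_i\kappa)=0.\tag{2.4}
$$
*Then, for all smooth $X_0,\dots,X_k$,*
$$
\sum_i\frac{\sqrt{s_i}}{\sinh(h_i+\sigma_i\kappa)}\,T(X_0,\dots,\partial_{i,h_i}X_i,\dots,X_k)=0.\tag{2.5}
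$$

*Proof.* From $JA_{i,l}=e^{\sigma_i\kappa}A_{i,l}J$ we get $J(\partial_{i,h}X)J=\partial_{i,h+\sigma_i\kappa}(JXJ)$. Under the transform $X\mapsto\chi_i^X$, the commutator with $A_{i,l}$ becomes multiplication by $-\sigma_i\sqrt{s_i}\,\xi_l$, and the anticommutator becomes $-2s_i^{-1/2}\partial/\partial\bar\xi_l$. Thus
$$
\frac{\sqrt{s_i}}{\sinh h}\,\chi_i^{\partial_{i,h}X}=-\Big(2\frac{\partial}{\partial\bar\xi_l}+\sigma_is_i\coth(h)\,\xi_l\Big)\chi_i^X .
$$
By Leibniz's rule and (2.4), the left side of (2.5) is the integral of
$$
-2\pi^{-n}\frac{\partial}{\partial\bar\xi_l}\Big(e^{-\nu|\xi|^2}\prod_i\chi_i^{JX_iJ}\Big).
$$
This integral vanishes, since the factors $\chi_i^{JX_iJ}$ and their first derivatives are bounded. ∎

We now prepare the convexity estimate. For $0<\varepsilon<1$ we always write $\theta=1-\varepsilon$; later $\theta$ will be $1/p$. For $u,v\in\mathbb R$, let
$$
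f_\varepsilon(u):=\frac{\sinh\varepsilon u}{\sinh\theta u},\qquad x_\varepsilon(u):=\frac{f_\varepsilon(u)}{f_\varepsilon(u)+e^{-u}},\qquad\frac1{W_\varepsilon(u,v)}:=1+\frac{f_\varepsilon(u-v)}{f_\varepsilon(u)f_\varepsilon(v)}.
$$
Removable singularities are filled in by continuity, and we drop the index $\varepsilon$ when it is clear. The addition formulas give
$$
x(\pm u)=e^{\pm\theta u}\frac{\sinh\varepsilon u}{\sinh u}=\frac{\coth\theta u\pm1}{\coth\theta u+\coth\varepsilon u},\tag{2.6}
$$
$$
x_\varepsilon(u)=1-x_{1-\varepsilon}(-u),\qquad W_\varepsilon(u,v)=1-W_{1-\varepsilon}(-u,-v).\tag{2.7}
$$
Set $(x_1,x_2,x_3,x_4):=(x(u),x(-u),x(v),x(-v))$. We have
$$
\frac{f(u-v)}{f(u)f(v)}=\frac{\coth\varepsilon v-\coth\varepsilon u}{\coth\theta v-\coth\theta u},
$$
so (2.6) yields
$$
W=\frac{x_1x_4-x_2x_3}{x_1+x_4-x_2-x_3}.\tag{2.8}
$$

We also need the sum, the product and the half-difference of $x(u)$ and $x(-u)$:
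$$
S(u)=1-\frac{\sinh(1-2\varepsilon)u}{\sinh u},\qquad P(u)=\Big(\frac{\sinh\varepsilon u}{\sinh u}\Big)^2,\qquad U(u)=\frac1{\coth\theta u+\coth\varepsilon u}.
$$
Put $\alpha:=(x_1+x_3)/2$ and $\beta:=(x_2+x_4)/2$. Then (2.8) can be rewritten as
$$
\frac{\alpha+\beta}2-W=\frac{S(u)-S(v)}4\cdot\frac{U(u)+U(v)}{U(u)-U(v)}.\tag{2.9}
$$
The function $U$ is odd and increasing, and $S$ is nondecreasing in $|u|$ when $\varepsilon\le1/2$. Therefore
$$
W\le\frac{\alpha+\beta}2\qquad\text{if }\varepsilon\le\tfrac12.\tag{2.10}
$$
If $\varepsilon<1/2$, the derivatives of $S$ and $-P$ with respect to $u^2$ are positive; see (2.12) below. Hence
$$
c_\varepsilon(u,v):=\frac{P(v)-P(u)}{S(u)-S(v)}
$$
extends to a positive continuous function on $\mathbb R^2$. Since $P=S^2/4-U^2$, the right side of (2.9) equals $(\alpha-\beta)^2/\big(2(\alpha+\beta+2c)\big)$. Equivalently,
$$
\frac2{W+c}=\frac1{\alpha+c}+\frac1{\beta+c}.\tag{2.11}
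$$

We recall some classical facts [18, Chapters 6, 7 and 12]. Here a *Pick function* is holomorphic on $\mathbb C\setminus(-\infty,0]$, real on $(0,\infty)$, and has nonnegative imaginary part on the upper half-plane. A *Stieltjes function* has the form $b+\int_{[0,\infty)}(t+\tau)^{-1}\mu(d\tau)$ with $b\ge0$ and $\mu\ge0$. For $\vartheta:(0,\infty)\to(0,\infty)$, the following properties are equivalent:

- $\vartheta$ is operator monotone;
- $\vartheta$ extends to a Pick function;
- $t/\vartheta(t)$ is operator monotone;
- $1/\vartheta$ is a Stieltjes function.

By Nevanlinna's representation, the divided difference of a Pick function at a fixed point of $(0,\infty)$ is a Stieltjes function.

**Lemma 2.2 (Operator monotonicity of the slope).** *Let $0<\varepsilon<1/2$, and regard $S$ as a function of $P\in(0,\varepsilon^2]$. There is a positive operator monotone function $\vartheta$ on $(0,\infty)$ such that $-dS/dP=1/\vartheta(P)$.*

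*Proof.* We first show that $-S$ extends to a Pick function of $P$. For $0<b<1$, let $y_b(z):=\sinh(b\sqrt z)/\sinh\sqrt z$. At $z=u^2$ we have $P=y_\varepsilon^2$ and $S=1-y_{1-2\varepsilon}$. On $\mathbb C\setminus(-\infty,-\pi^2]$, Euler's product gives
$$
-\log y_b(z)=-\log b+\int_{\pi^2}^\infty n_b(t)\Big(\frac1t-\frac1{t+z}\Big)dt,\qquad n_b(t):=\Big\lfloor\frac{\sqrt t}\pi\Big\rfloor-\Big\lfloor\frac{b\sqrt t}\pi\Big\rfloor.\tag{2.12}
$$
Since $\varepsilon<1/2$, we have $2n_\varepsilon\ge\lfloor\sqrt t/\pi\rfloor\ge n_{1-2\varepsilon}\ge0$. In particular, the integer $n_\varepsilon$ is at least $1$ on $[\pi^2,\infty)$. Put $L:=-2\log y_\varepsilon$. For $\operatorname{Im}z>0$ it follows that
$$
\operatorname{Im}L(z)\ge2\arg(z+\pi^2),\qquad0<-\operatorname{Im}\log y_{1-2\varepsilon}(z)\le\operatorname{Im}L(z).\tag{2.13}
$$

By the first inequality and conjugation symmetry, the open set $\mathcal O:=\{|\operatorname{Im}L|<\pi\}$ lies in the half-plane $\operatorname{Re}z>-\pi^2$. In that half-plane, $\operatorname{Re}L\to-\infty$ as $z\to-\pi^2$ and $\operatorname{Re}L\to+\infty$ as $z\to\infty$. So $L$ is a proper map from $\mathcal O$ to the strip $\{|\operatorname{Im}w|<\pi\}$. Only real points have real images, and $L'>0$ on $(-\pi^2,\infty)$. Each real value therefore has exactly one preimage, which is simple. Thus the map has degree one and is biholomorphic.

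Consequently $z$ and $S$ are holomorphic functions of $P=e^{-L}\in\mathbb C\setminus(-\infty,0]$. The second inequality in (2.13) shows that $-S$ is a Pick function of $P$.

Since $S=2\varepsilon$ at $P=\varepsilon^2$, the function $R:=(\varepsilon^2-P)/(S-2\varepsilon)$ is the reciprocal of a Stieltjes function. It is thus positive and operator monotone, and $Q:=1/(1+\varepsilon+2R)$ is a Stieltjes function.

Next we compute the slope. By (2.6) and (2.7), the quantity $\ell:=\log\big(x^\varepsilon(1-x)^\theta\big)$ takes the same value at $x_1=x(u)$ and at $x_2=x(-u)$. Hence $dx_j/d\ell=x_j(1-x_j)/(\varepsilon-x_j)$ for $u\ne0$. We also have
$$
\frac1{\varepsilon-x_1}+\frac1{\varepsilon-x_2}=\frac{2\varepsilon-S}{\varepsilon^2-\varepsilon S+P}=\frac1{\varepsilon+R}.
$$
With $Z:=(1-x_1)(1-x_2)=1-S+P$, this gives
$$
\frac{d\log P}{d\ell}=2+\frac\theta{\varepsilon+R},\qquad\frac{d\log Z}{d\ell}=2-\frac\varepsilon{\varepsilon+R}.
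$$
Therefore $P\,dZ/dP=Z(1-Q)$. A direct expansion shows that $(S-2\varepsilon)/Q+(1+\varepsilon)Z=\theta(1-P)$. Combining the two identities,
$$
-P\frac{dS}{dP}=1-2\varepsilon-\frac{\varepsilon}{1+\varepsilon}(S-2\varepsilon)+\frac\theta{1+\varepsilon}(PQ-Q).
$$
By analytic continuation this holds for all $P>0$. The functions $-S$, $PQ$ and $-Q$ are Pick functions, so the left side is one too. It is positive on $(0,\infty)$, hence operator monotone. The same is then true of $\vartheta:=P/(-P\,dS/dP)$. ∎

Consider the functions of several positive variables built from the coordinates by repeated use of the operations $(t_1,t_2)\mapsto t_2\vartheta(t_1/t_2)$, with $\vartheta$ positive and operator monotone. These operations include positive linear combinations and harmonic means. We call *mean* any positive pointwise limit of such functions; no normalization is imposed.

A mean $\Phi$ is nondecreasing and homogeneous of degree one. The monotonicity and transformer inequalities of Kubo and Ando [14] give the following rule. If $(w_j)$ and $(w_j')$ are two families of commuting positive definite matrices and $C$ is a rectangular matrix, then
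$$
Cw_jC^*\le w_j'\ \text{ for all }j\qquad\Longrightarrow\qquad C\,\Phi(w)\,C^*\le\Phi(w').\tag{2.14}
$$

**Lemma 2.3 (Interpolation between exponents).** *Let $0<\bar\varepsilon<1/2$. There is a mean $\Phi$ of four variables such that, for $0<\varepsilon\le\bar\varepsilon$ and $u,v\in\mathbb R$,*
$$
\Phi\big(x_\varepsilon(u),x_\varepsilon(-u),x_\varepsilon(v),x_\varepsilon(-v)\big)\ge c_\varepsilon(u,v),
$$
*with equality when $\varepsilon=\bar\varepsilon$.*

*Proof.* Put $\bar b:=\bar\varepsilon/(1-\bar\varepsilon)\in(0,1)$ and
$$
m(t_1,t_2):=\frac{t_1^{1+\bar b}-t_2^{1+\bar b}}{t_1^{\bar b}-t_2^{\bar b}},\qquad\tilde m(t_1,t_2):=\frac{t_1t_2}{m(t_1,t_2)}.
$$
Both are means, because $m(t,1)=t+(t-1)/(t^{\bar b}-1)$ and $(t^{\bar b}-1)/(t-1)$ is a Stieltjes function. Let $\vartheta$ be given by Lemma 2.2 for $\bar\varepsilon$. Set $m_\tau:=\tau\,m(x_1,x_2)+(1-\tau)\,m(x_3,x_4)$, define $\tilde m_\tau$ in the same way, and let
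$$
\frac1{\Phi(x_1,x_2,x_3,x_4)}:=\int_0^1\frac{d\tau}{m_\tau\,\vartheta(\tilde m_\tau/m_\tau)}.
$$
Riemann sums show that $\Phi$ is a mean.

With $b:=\varepsilon/\theta\le\bar b$ and $w:=\theta u$, formula (2.6) gives
$$
m\big(x_\varepsilon(u),x_\varepsilon(-u)\big)=\frac{\sinh bw}{\sinh(1+b)w}\cdot\frac{\sinh(1+\bar b)w}{\sinh\bar bw}.\tag{2.15}
$$
If $\varepsilon=\bar\varepsilon$, then $m_\tau=1$ and $\tilde m_\tau=\tau P(u)+(1-\tau)P(v)$. So $1/\Phi$ is the average of $-dS/dP$ between $P(u)$ and $P(v)$, which is $1/c_{\bar\varepsilon}(u,v)$. This proves the equality.

Every pair of positive numbers with $m=1$ has the form $(x_{\bar\varepsilon}(u),x_{\bar\varepsilon}(-u))$. By homogeneity, we have thus shown that
$$
\Phi(x_1,x_2,x_3,x_4)=\frac{x_3x_4-x_1x_2}{x_1+x_2-x_3-x_4},\tag{2.16}
$$
with positive denominator, whenever $m(x_1,x_2)=m(x_3,x_4)$ and $|\log(x_1/x_2)|>|\log(x_3/x_4)|$.

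Now let $\varepsilon\le\bar\varepsilon$. By symmetry and continuity we may assume $|u|>|v|$. For $w>0$, the logarithmic derivative of (2.15) in $w$ is
$$
[\psi(1+\bar b)-\psi(\bar b)]-[\psi(1+b)-\psi(b)],\qquad\psi(t):=t\coth(tw).
$$
It is nonnegative because $\psi$ is convex. Hence $\eta:=m(x_3,x_4)/m(x_1,x_2)\le1$. Monotonicity of $\Phi$ and (2.16) give
$$
\Phi(x_1,x_2,x_3,x_4)\ge\Phi(\eta x_1,\eta x_2,x_3,x_4)=\frac{P(v)-\eta^2P(u)}{\eta S(u)-S(v)}\ge\frac{P(v)-P(u)}{S(u)-S(v)}.\qquad∎
$$

Our first main result plays the role of the sub-commutation estimate for $B^\varphi$ in [5].

**Theorem 2.4 (Comparison of forms).** *Let $\mathcal H_0,\dots,\mathcal H_k$ be finite-dimensional Hilbert spaces, and let $u_i$ be a Hermitian operator on $\mathcal H_i$. Let $\varepsilon_i>0$ and $v_i\in\mathbb R$ satisfy*
$$
\sum_i\varepsilon_i<1,\qquad\sum_ix_{\varepsilon_i}(v_i)\le1,\qquad\sum_ix_{\varepsilon_i}(-v_i)\le1.\tag{2.17}
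$$
*Let $K$ be a Hermitian operator on $\bigoplus_i\mathcal H_i$ with zero diagonal blocks. If*
$$
-K\le\bigoplus_ie^{u_i},\qquad-K\le\bigoplus_ie^{-u_i},\qquad K\le\bigoplus_if_{\varepsilon_i}(u_i),
$$
*then*
$$
-K\le\bigoplus_i\frac{f_{\varepsilon_i}(u_i-v_i)}{f_{\varepsilon_i}(v_i)}.
$$

*Proof.* We write $f$, $x(\pm u)$, $x(\pm v)$, $\alpha$, $\beta$, $W$ for the block diagonal operators obtained by evaluating these functions at $(\varepsilon_i,u_i,v_i)$. They commute with each other. Let $\Gamma:=1-f^{-1/2}Kf^{-1/2}$. The hypotheses say that $0\le\Gamma\le x(\pm u)^{-1}$, and we must prove $\Gamma\le W^{-1}$.

Write $\Gamma=V^*V$ with $V=(V_0,\dots,V_k)$. The diagonal blocks of $\Gamma$ are identities, so each $V_i$ is an isometry. For positive definite $w$, the inequality $\Gamma\le w^{-1}$ is equivalent to $VwV^*\le1$. This holds for $w=x(\pm u)$ by hypothesis, and for $w=x(\pm v)$ by (2.17). Taking averages,
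$$
V\alpha V^*\le1,\qquad V\beta V^*\le1.\tag{2.18}
$$
If all $\varepsilon_i\le1/2$, then (2.10) and (2.18) give $VWV^*\le1$, and we are done.

Otherwise we may assume $\varepsilon_0>1/2$. Put $\bar\varepsilon:=1-\varepsilon_0$, so that $\varepsilon_i<\bar\varepsilon<1/2$ for $i\ge1$. Let $C_i:=V_0^*V_i$. Compressing the four inequalities $VwV^*\le1$ by $V_0$ and using (2.7), we obtain
$$
\sum_{i\ge1}C_i\,x_{\varepsilon_i}(\pm u_i)\,C_i^*\le x_{\bar\varepsilon}(\mp u_0),\qquad\sum_{i\ge1}C_i\,x_{\varepsilon_i}(\pm v_i)\,C_i^*\le x_{\bar\varepsilon}(\mp v_0).
$$
Let $c_i:=c_{\varepsilon_i}(u_i,v_i)$ for $i\ge1$, and $\bar c:=c_{\bar\varepsilon}(-u_0,-v_0)$. Lemma 2.3 and (2.14) give
$$
\sum_{i\ge1}C_ic_iC_i^*\le\bar c.\tag{2.19}
$$

Take a vector $\zeta=(\zeta_i)$ and put $\eta:=\sum_{i\ge1}C_i\zeta_i$. We have $\|V\zeta\|\ge\|V_0^*V\zeta\|=\|\zeta_0+\eta\|$. Together with the dual form of (2.19), this yields
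$$
\|V\zeta\|^2+\sum_{i\ge1}\langle\zeta_i,c_i^{-1}\zeta_i\rangle\ge\|\zeta_0+\eta\|^2+\langle\eta,\bar c^{-1}\eta\rangle\ge\langle\zeta_0,(1+\bar c)^{-1}\zeta_0\rangle,
$$
where the last step minimizes over $\eta$. Setting $c_0:=-1-\bar c$ and $c:=\bigoplus_{i\ge0}c_i$, we have proved that $\Gamma+c^{-1}\ge0$.

By (2.18), $\Gamma+c^{-1}$ is at most $\alpha^{-1}+c^{-1}$ and at most $\beta^{-1}+c^{-1}$. Both bounds are positive definite, since $0<\alpha,\beta<1$. By monotonicity of the operator harmonic mean, $\Gamma+c^{-1}$ is at most their harmonic mean.

Identity (2.11) holds on the blocks $i\ge1$, and on the block $0$ by (2.7). Since $(t^{-1}+c^{-1})^{-1}=c-c^2/(t+c)$, it says that this harmonic mean equals $W^{-1}+c^{-1}$. Hence $\Gamma\le W^{-1}$. ∎

Our second main result is the symmetric form of Young's inequality.

**Theorem 2.5 (Thermal states are extremal).** *Assume (2.1), and let $p_0,\dots,p_k\in[1,\infty]$. For all nonzero trace class operators $X_0,\dots,X_k$,*
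$$
|I_0(X)|\le G^n\prod_i\|X_i\|_{p_i},\qquad G:=\sup_{E_0,\dots,E_k\ge0}\ \frac{\prod_i\mathsf n_{p_i}(E_i)^{-1}}{\sum_is_i(E_i+\frac12)}.
$$

*Proof.* Put $\theta_i=1/p_i$ and $\varepsilon_i=1-\theta_i$.

*Step 1: reductions.* With $z=E/(E+1)$,
$$
\mathsf n_p(E)^{-1}=(E+1)^{1/p'}\Big(\frac{1-z^p}{1-z}\Big)^{1/p}.\tag{2.20}
$$
The last factor lies between $1$ and $p^{1/p}$, and extends continuously to $(1/p,z)\in[0,1]^2$. If $\sum_i\varepsilon_i>1$, then $G=\infty$ and there is nothing to prove.

If $\sum_i\varepsilon_i\le1$, replace $\varepsilon_i$ by $(1-\tau)\varepsilon_i+\tau/(k+2)$. By (2.20), the new constant is at most $(1+o(1))\,G^{1-\tau}M^\tau$ as $\tau\to0$, where
$$
M:=\sup_E\frac{\prod_i(E_i+1)^{1/(k+2)}}{\sum_is_i(E_i+\frac12)}<\infty .
$$
The norms of a trace class operator are continuous in $1/p$. We may therefore assume that all $\varepsilon_i>0$ and that $\sum_i\varepsilon_i<1$.

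By (2.3), polar decomposition and the Cauchy–Schwarz inequality,
$$
|I_\nu(X)|^2\le I_\nu(|X_0|,\dots,|X_k|)\,I_\nu(|X_0^\dagger|,\dots,|X_k^\dagger|).
$$
Moreover $JX_iJ\to X_i$ in trace norm as $\kappa\to0$. So it suffices to prove, for fixed $\nu>0$ and all small $\kappa>0$, that
$$
T(X)\le G^n\prod_i\|X_i\|_{p_i}\qquad\text{for all }X_i\ge0.\tag{2.21}
$$

*Step 2: choice of the weights.* Let $s_*:=\max_is_i$. For $\Lambda>2s_*$ and $\kappa\ge0$, let $b_i>\kappa/\varepsilon_i$ be the unique solution of
$$
s_i\big[\coth(\theta_ib_i+\kappa)+\coth(\varepsilon_ib_i-\kappa)\big]=\Lambda .
$$
It depends continuously on $(\Lambda,\kappa)$. Put $v_i:=\sigma_ib_i$ and
$$
\Xi(\Lambda,\kappa):=\frac1\Lambda\Big(2\nu+\sum_is_i\coth(\theta_ib_i+\kappa)\Big).
$$
By (2.1), $\sum_is_i\ge2s_*$, so $\Xi>1$ at $\Lambda_1:=2s_*+\nu$. As $\Lambda\to\infty$, we have $\Xi(\Lambda,0)\to\sum_i\varepsilon_i<1$. Choose $\Lambda_2>\Lambda_1$ with $\Xi(\Lambda_2,0)<1$. For small $\kappa$ there is then a $\Lambda\in[\Lambda_1,\Lambda_2]$ with $\Xi(\Lambda,\kappa)=1$, and we fix it. For every $j$,
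$$
2\nu+\sum_{i\ne j}s_i\coth(\theta_ib_i+\kappa)-s_j\coth(\varepsilon_jb_j-\kappa)=0.\tag{2.22}
$$
At $\kappa=0$, formulas (2.6) and (2.1) give $\sum_ix_{\varepsilon_i}(\pm v_i)=\Xi(\Lambda,0)-2\nu/\Lambda$ for every $\Lambda$. By uniform continuity on $[\Lambda_1,\Lambda_2]$, our choice satisfies
$$
\sum_ix_{\varepsilon_i}(\pm v_i)\le1-2\nu/\Lambda_2+o(1)\qquad(\kappa\to0).
$$
Hence (2.17) holds for small $\kappa$. We fix such a $\kappa>0$.

*Step 3: a smooth maximizer.* The positive part of the unit ball of the Schatten class $p_i$ is weakly compact. Since $J$ is Hilbert–Schmidt, $X\mapsto JXJ$ sends weakly convergent sequences to sequences converging in trace norm. So $T$ attains its maximum on the product of these sets. Let $X=(X_i)$ be a maximizer. The maximum is positive and $\|X_i\|_{p_i}=1$. Put $\hat T:=T/T(X)$.

We write $\hat T[Y_i]$ or $\hat T[Y_i,Y_j]$ for the value of $\hat T$ when the indicated entries of $X$ are replaced. By (2.3), $\hat T[Y_i]=\operatorname{Tr}[JZ_iJ\,Y_i]$ with $Z_i$ bounded, positive and injective. The equality case of Hölder's inequality gives
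$$
X_i^{p_i-1}=JZ_iJ,\qquad\hat T[Y_i]=\operatorname{Tr}[X_i^{p_i-1}Y_i].\tag{2.23}
$$
In particular $X_i$ is injective and $X_i^{p_i-1}$ is smooth. With $t:=\min(1,1/(p_i-1))$, operator monotonicity gives
$$
0\le X_i\le X_i^{t(p_i-1)}\le\|Z_i\|^tJ^{2t}.
$$
Hence $X_i$ is smooth too.

*Step 4: the second variation.* Let $\lambda_1,\lambda_2,\ldots>0$ be the eigenvalues of $X_i$, and write operators in an orthonormal eigenbasis. For a positive function $w$ on $\mathbb R$, set
$$
u_{mm'}:=\frac{p_i}2\log\frac{\lambda_m}{\lambda_{m'}},\qquad\|\delta\|_{i,w}^2:=\sum_{m,m'}w(u_{mm'})\,(\lambda_m\lambda_{m'})^{p_i/2-1}|\delta_{mm'}|^2 .
$$
For trace class $\delta=(\delta_i)$, consider the Hermitian form
$$
K(\delta):=\sum_{i\ne j}\hat T[\delta_i^\dagger,\delta_j].
$$
Let $F_i(u):=f_{\varepsilon_i}(u-v_i)/f_{\varepsilon_i}(v_i)$. We claim that
$$
K(\delta)+\sum_i\|\delta_i\|_{i,F_i}^2\ge0.\tag{2.24}
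$$

Fix $d\ge1$. Let $\mathcal H_i$ be the space of matrices $\delta_i$ supported on the first $d$ eigenvectors and satisfying $\operatorname{Tr}[X_i^{p_i-1}\delta_i]=0$, with the norm $\|\cdot\|_{i,1}$. Entrywise multiplication by $u_{mm'}$ produces a zero diagonal, so it defines a Hermitian operator $u_i$ on $\mathcal H_i$. We check the hypotheses of Theorem 2.4.

Let $B:=\sum_i\delta_iX_i^{-1}$, where the $i$th term is a finite rank operator acting on the $i$th tensor factor. The operator $B(\bigotimes_iX_i)B^\dagger$ is positive. By (2.3), $\hat T$ is a positive functional on the tensor product. Applying it and using (2.23), we get
$$
0\le K(\delta)+\sum_i\operatorname{Tr}[X_i^{p_i-1}\delta_iX_i^{-1}\delta_i^\dagger]=K(\delta)+\sum_i\|\delta_i\|^2_{i,e^u}.
$$
Replacing $\delta$ by $\delta^\dagger$ gives the same inequality with $e^{-u}$.

If the $\delta_i\in\mathcal H_i$ are Hermitian, then $X_i+t\delta_i\ge0$ for small real $t$. The perturbation is confined to a finite block, and
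$$
\frac{\lambda_m^{p_i-1}-\lambda_{m'}^{p_i-1}}{\lambda_m-\lambda_{m'}}=(\lambda_m\lambda_{m'})^{p_i/2-1}f_{\varepsilon_i}(u_{mm'}).
$$
The usual second-order expansion of a trace function therefore gives
$$
\|X_i+t\delta_i\|_{p_i}=1+\frac{t^2}2\|\delta_i\|^2_{i,f_{\varepsilon_i}}+o(t^2),\qquad\hat T(X+t\delta)=1+\frac{t^2}2K(\delta)+o(t^2).
$$
By maximality, $K(\delta)\le\sum_i\|\delta_i\|^2_{i,f_{\varepsilon_i}}$. Both sides are additive over the Hermitian and anti-Hermitian parts of $\delta$, since $f_{\varepsilon_i}$ is even. So this inequality holds on all of $\bigoplus_i\mathcal H_i$. Theorem 2.4 now gives (2.24) on that space.

Next, take trace class operators $\delta_i$ with $\operatorname{Tr}[X_i^{p_i-1}\delta_i]=0$ and $\|\delta_i\|_{i,F_i}<\infty$. Truncate them to $d\times d$ matrices, and restore the constraint by changing the first diagonal entry. The correction tends to zero as $d\to\infty$. The approximations converge in trace norm and in $\|\cdot\|_{i,F_i}$, so (2.24) passes to the limit.

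Finally, add $\mu_iX_i$ to such a $\delta_i$, with $\mu_i\in\mathbb C$. By (2.23) and $F_i(0)=1$, the cross terms vanish. The left side of (2.24) increases by
$$
\sum_{i\ne j}\bar\mu_i\mu_j+\sum_i|\mu_i|^2=\Big|\sum_i\mu_i\Big|^2.
$$
This proves (2.24) in general.

*Step 5: the gradients vanish.* Define the smooth operators
$$
\delta_i:=\frac{\sqrt{s_i}}{\sinh(\theta_iv_i+\sigma_i\kappa)}\,\partial_{i,\theta_iv_i}X_i .
$$
Fix $j$. Apply Lemma 2.1 with $\delta_j^\dagger$ in place of $X_j$, with $h_j=-\varepsilon_jv_j$, and with $h_i=\theta_iv_i$ for $i\ne j$. Condition (2.4) is exactly (2.22). Using (2.23) and $\operatorname{Tr}[Z\,\partial_{j,-h}Y]=-\operatorname{Tr}[Y\,\partial_{j,h}Z]$, we obtain
$$
\sum_{i\ne j}\hat T[\delta_j^\dagger,\delta_i]+\frac{\sqrt{s_j}}{\sinh(\varepsilon_jv_j-\sigma_j\kappa)}\operatorname{Tr}\big[\delta_j^\dagger\,\partial_{j,\varepsilon_jv_j}X_j^{p_j-1}\big]=0.\tag{2.25}
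$$
The eigenvectors of $X_j$ lie in the domains of $a_l$ and $a_l^\dagger$, because $X_j$ is smooth. Dropping the indices $j$ and $l$, we have
$$
(\partial_{\theta v}X)_{mm'}=2(\lambda_m\lambda_{m'})^{1/2}\sinh\big(\theta(v-u_{mm'})\big)A_{mm'},
$$
$$
(\partial_{\varepsilon v}X^{p-1})_{mm'}=2(\lambda_m\lambda_{m'})^{(p-1)/2}\sinh\big(\varepsilon(v-u_{mm'})\big)A_{mm'}.
$$
Hence the last term of (2.25), which is finite, equals $r_j\|\delta_j\|_{j,F_j}^2$, where
$$
r_j:=\frac{\sinh(\theta_jb_j+\kappa)}{\sinh\theta_jb_j}\cdot\frac{\sinh\varepsilon_jb_j}{\sinh(\varepsilon_jb_j-\kappa)}>1 .
$$
Summing (2.25) over $j$ gives $K(\delta)+\sum_jr_j\|\delta_j\|^2_{j,F_j}=0$. Comparison with (2.24) forces $\delta_j=0$ for every $j$.

The mode $l$ was arbitrary. Taking adjoints, we find for either sign $\sigma_j$ that
$$
a_lX_j=z_jX_ja_l,\qquad X_ja_l^\dagger=z_ja_l^\dagger X_j\qquad(1\le l\le n),
$$
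where $z_j:=e^{-2\theta_jb_j}$. The first relation shows that the vacuum is an eigenvector of $X_j$. The second then shows that $X_j$ is a multiple of $z_j^N$.

Thus $JX_jJ$ is a multiple of a thermal state, and $\|JX_jJ\|_{p_j}\le1$. By (2.2), $T(X)\le G^n$. Since $X$ is a maximizer, (2.21) follows. ∎

**Remark 2.6 (Birth–death case).** Let $n=1$, $\sigma=1$ and $X=e^{-2\theta vN}\phi(N)$. The pairing $\operatorname{Tr}[(\partial_{\theta v}X)^\dagger\,\partial_{\varepsilon v}X^{p-1}]$ of Step 5 is then a constant multiple of
$$
\sum_m(m+1)e^{-2vm}\,\partial\phi(m)\,\partial(\phi^{p-1})(m).
$$
This is the integrated functional $B^\varphi$ of [5], for $\varphi(t)=t^p$ and a linear birth–death process with geometric stationary law.

**Remark 2.7 (Role of the two regularizations).** The operator $J$ provides a smooth maximizer and the strict inequality $r_j>1$. The noise $\nu$ leaves enough room in (2.17) to absorb the effect of $J$. Since both are removed in the limit, the proof does not describe the cases of equality in Theorem 2.5.

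## 3. Applications

We return to the setting of the introduction, where $\sum_{i=1}^k\sigma_is_i=1$. Let $\Pi:=(-1)^N$, and let $X^{\mathsf T}$ be the transpose in the Fock basis. We use Parseval's formula for trace class operators,
$$
\operatorname{Tr}[YZ]=\pi^{-n}\int_{\mathbb C^n}\operatorname{Tr}[YD(\xi)]\operatorname{Tr}[ZD(-\xi)]\,d\xi.\tag{3.1}
$$

### 3.1. Young's inequality for beam splitters and amplifiers

The following corollary contains the conjecture (1.2).

**Corollary 3.1 (Sharp Young inequality).** *Let $n,k\ge1$ and $p_1,\dots,p_k,r\in[1,\infty]$. Then*
$$
\sup\frac{\|\mathcal B(X_1,\dots,X_k)\|_r}{\prod_i\|X_i\|_{p_i}}=\mathcal C^n,\qquad\mathcal C:=\sup_{E_1,\dots,E_k\ge0}\frac{\mathsf n_r\big(\sum_is_i(E_i+\frac12)-\frac12\big)}{\prod_i\mathsf n_{p_i}(E_i)},
$$
*where the first supremum is over nonzero trace class operators. The constant is finite if and only if $\sum_i1/p_i'\le1/r'$. If this inequality is strict, the supremum is attained by thermal states.*

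*Proof.* Thermal inputs give the lower bound, by (1.1). For the upper bound, set $s_0=1$, $\sigma_0=-1$ and $p_0=r'$. Then (2.1) holds and $\chi_0^{X_0}(\xi)=\operatorname{Tr}[\Pi X_0^{\mathsf T}\Pi\,D(-\xi)]$. By (3.1),
$$
I_0(X_0,\dots,X_k)=\operatorname{Tr}\big[\Pi X_0^{\mathsf T}\Pi\;\mathcal B(X_1,\dots,X_k)\big].
$$
Hölder's inequality applied to thermal states shows that $G\le\mathcal C$. The map $X_0\mapsto\Pi X_0^{\mathsf T}\Pi$ is a bijection preserving every Schatten norm, so Theorem 2.5 and duality give the upper bound.

By (2.20), the ratio defining $\mathcal C$ is within constant factors of $\prod_i(E_i+1)^{1/p_i'}/\max_i(E_i+1)^{1/r'}$. This proves the last two assertions. ∎

**Remark 3.2 (Multiplicativity).** The constant for $n$ modes is the $n$th power of the constant for one mode. Entanglement between the modes of an input therefore gives no advantage.

### 3.2. Entropy photon-number inequalities

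Let $H(\rho):=-\operatorname{Tr}[\rho\log\rho]$ and $g(E):=(E+1)\log(E+1)-E\log E$. The entropy photon number of a state $\rho$ is $\mathcal N(\rho):=g^{-1}(H(\rho)/n)\in[0,\infty]$. We pass from Young's inequality to entropies as Lieb did in the classical case [15].

**Corollary 3.3 (Entropy photon numbers).** *For all states $\rho_1,\dots,\rho_k$,*
$$
\mathcal N\big(\mathcal B(\rho_1,\dots,\rho_k)\big)+\tfrac12\ge\sum_is_i\big(\mathcal N(\rho_i)+\tfrac12\big),
$$
*with equality for thermal states. In particular, the amplifier satisfies*
$$
\mathcal N\big(\mathcal B(\rho_1,\rho_2)\big)\ge\gamma\,\mathcal N(\rho_1)+(\gamma-1)\big(\mathcal N(\rho_2)+1\big).
$$

*Proof.* Define $\Psi$ on $[0,\infty)^k$ by $\Psi(g(E_1),\dots,g(E_k)):=g(E)$, with $E$ as in (1.1). We first show that $\Psi$ is convex. By the Cauchy–Schwarz inequality, its Hessian is nonnegative as soon as
$$
\sum_is_i\,q(E_i)\le q(E),\qquad\text{where }q:=-g'/g''.
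$$
Now $q(E)=M(E,E+1)$, where
$$
M(t_1,t_2):=\int_0^1\frac{t_1t_2}{\tau t_1+(1-\tau)t_2}\,d\tau
$$
is symmetric, concave and homogeneous of degree one. The required inequality follows from the superadditivity of $M$, because
$$
(E,E+1)=\sum_{\sigma_i=1}s_i\,(E_i,E_i+1)+\sum_{\sigma_i=-1}s_i\,(E_i+1,E_i).
$$

Let $h\mapsto\mu_0+\sum_i\mu_ih_i$ be the tangent plane to $\Psi$ at an interior point. It lies below $\Psi$, and $\mu_i>0$ for $i\ge1$. The Rényi entropy $H_p(\rho):=-p'\log\|\rho\|_p$ increases to $H(\rho)$ as $p\downarrow1$. We have
$$
(E+1)^p-E^p=p\int_0^1(E+t)^{p-1}dt,\qquad g(E)=1+\int_0^1\log(E+t)\,dt .
$$
Jensen's inequality therefore gives, for all $E\ge0$,
$$
g(E)-1+\frac{\log p}{p-1}\le\frac{H_p(\omega_E)}n\le g(E).
$$
Apply Corollary 3.1 with $1/r'=\tau$ and $1/p_i'=\tau\mu_i$, for small $\tau>0$. Taking logarithms, we obtain
$$
H_r\big(\mathcal B(\rho_1,\dots,\rho_k)\big)-\sum_i\mu_iH_{p_i}(\rho_i)\ge n\Big(\mu_0-1+\frac{\log r}{r-1}\Big).
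$$
Letting $\tau\to0$ gives $H(\mathcal B(\rho_1,\dots,\rho_k))\ge n\mu_0+\sum_i\mu_iH(\rho_i)$. If some $H(\rho_i)$ is infinite, we are done. Otherwise we take the supremum over tangent planes, which equals $\Psi$ since $\Psi$ is convex and continuous. ∎

**Remark 3.4 (Beam splitter case).** For the beam splitter and states of finite energy, Corollary 3.3 recovers the inequality proved in [17]. Our proof does not use that result.

### 3.3. Convolution of operators

Werner [19] defined the convolution of two operators as the function
$$
(X*Y)(\zeta):=\operatorname{Tr}\big[X\,D(\zeta)\Pi Y\Pi D(\zeta)^\dagger\big],\qquad\zeta\in\mathbb C^n .
$$
Equip $\mathbb C^n$ with the measure $\pi^{-n}d\zeta$. Werner proved that $\|X*Y\|_{L^r}\le\|X\|_p\|Y\|_q$ when $1/p+1/q=1+1/r$. The best constant is obtained from the amplifier in the limit of large gain.

**Corollary 3.5 (Sharp Werner inequality).** *Let $p,q\in[1,\infty]$ and $r\in[1,\infty)$ satisfy $1/p+1/q\ge1+1/r$. For trace class $X$ and $Y$,*
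$$
\|X*Y\|_{L^r}\le\mathcal W^n\|X\|_p\|Y\|_q,\qquad\mathcal W:=\sup_{E_1,E_2\ge0}\frac{r^{-1/r}(E_1+E_2+1)^{-1/r'}}{\mathsf n_p(E_1)\,\mathsf n_q(E_2)},
$$
*and the constant is optimal.*

*Proof.* By (3.1),
$$
(X*Y)(\zeta)=\pi^{-n}\int\operatorname{Tr}[XD(\xi)]\operatorname{Tr}[YD(\xi)]\,e^{\bar\xi\cdot\zeta-\xi\cdot\bar\zeta}\,d\xi .
$$
For thermal states this equals $t^{-n}e^{-|\zeta|^2/t}$ with $t=E_1+E_2+1$. So the constant cannot be smaller than $\mathcal W^n$.

Let $\mathcal B_\gamma$ be the amplifier of gain $\gamma$, and put $\phi_\gamma:=\mathcal B_\gamma(X,Y^{\mathsf T})*\omega_0$. Then
$$
\gamma^n\phi_\gamma(\sqrt\gamma\,\zeta)=\pi^{-n}\int\operatorname{Tr}[XD(\xi)]\operatorname{Tr}\big[YD(\sqrt{1-1/\gamma}\;\xi)\big]\,e^{-|\xi|^2/(2\gamma)}\,e^{\bar\xi\cdot\zeta-\xi\cdot\bar\zeta}\,d\xi .
$$
Dilations are strongly continuous on $L^2$, so this converges to $(X*Y)(\zeta)$ as $\gamma\to\infty$. Werner's inequality with exponents $(r,1)$ gives $\|\phi_\gamma\|_{L^r}\le\|\mathcal B_\gamma(X,Y^{\mathsf T})\|_r$. Let $\mathcal C_\gamma$ be the constant of Corollary 3.1 for $\mathcal B_\gamma$. By Fatou's lemma,
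$$
\|X*Y\|_{L^r}\le\liminf_{\gamma\to\infty}\big(\gamma^{1/r'}\mathcal C_\gamma\big)^n\,\|X\|_p\|Y\|_q .
$$
Finally, $\mathsf n_r(E)\le r^{-1/r}E^{-1/r'}$, and the output energy in (1.1) is at least $(\gamma-1)(E_1+E_2+1)$. Hence $(\gamma-1)^{1/r'}\mathcal C_\gamma\le\mathcal W$, which completes the proof. ∎

**Remark 3.6 (Ambiguity functions).** For $p=q=1$ we have $\mathcal W=r^{-1/r}$. Applied to rank one projections, Corollary 3.5 then gives Lieb's sharp bound on the $L^{2r}$ norms of ambiguity functions [16].
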